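\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{a4wide}
\usepackage{tikz}

\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\varrho}
\newcommand{\vv}{{\bf v}}
\newcommand{\vx}{{\bf x}}
\newcommand{\Div}{{\rm div}_\vx}
\newcommand{\Grad}{\nabla_\vx}
\newcommand{\Ub}{\overline{U}}
\newcommand{\ph}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Crossing Shocks Make the Full Euler System Ill-Posed in the Class of Piecewise Smooth Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\textbf{Abstract:} Convex integration has shown that in several space dimensions a shock destroys the uniqueness of admissible weak solutions to the Euler system. The additional solutions are very irregular, which leaves the possibility that uniqueness holds among the piecewise smooth flows of classical gas dynamics. We prove that it does not. For every ideal gas with adiabatic exponent $1<\gamma\le\frac53$ we construct two-dimensional initial data, away from vacuum, whose only discontinuities are four Lax shocks meeting at a point, and which launch two piecewise smooth admissible solutions. In the first one the shocks keep crossing in a regular reflection. In the second one a Mach stem and two slip lines grow out of the crossing point. The data are arbitrarily small $C^m$ perturbations of steady Riemann data. A periodic version has uncountably many piecewise smooth admissible solutions.

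\section{Introduction}

We consider the full Euler system in the plane,
\begin{equation}\label{eq:euler}
\begin{split}
\partial_t \vr + \Div (\vr\vv) &= 0, \\
\partial_t (\vr\vv) + \Div(\vr\vv\otimes \vv)+\Grad p &= 0, \\
\partial_t \Big(\tfrac12\vr|\vv|^2 + c_vp\Big) + \Div \Big[\Big(\tfrac12\vr|\vv|^2 + (c_v+1)p\Big)\vv\Big] &= 0.
\end{split}
\end{equation}
The state $U=(\vr,\vv,p)$ consists of the density $\vr>0$, the velocity $\vv=(u,v)$ and the pressure $p>0$, which depend on $t$ and $\vx=(x,y)$. The gas is ideal, with specific heat $c_v$, adiabatic exponent $\gamma=1+1/c_v$, sound speed $c=\sqrt{\gamma p/\vr}$ and entropy $s=\log(p^{c_v}\vr^{-c_v-1})$. We prescribe
\begin{equation}\label{eq:initial}
U(0,\cdot)=U^0
\end{equation}
and call a weak solution \emph{admissible} if
\begin{equation}\label{eq:entropy}
\partial_t(\vr s)+\Div(\vr s\vv)\ge0.
\end{equation}

In one space dimension the entropy condition gives uniqueness among solutions of small total variation, see \cite{BDL}. In two dimensions it fails to do so among bounded solutions. This was discovered for the isentropic system by De Lellis and Sz\'ekelyhidi \cite{DLSz} and extended to Riemann data, Lipschitz data and smooth data in \cite{CDK}, \cite{MK}, \cite{CKMS}. For \eqref{eq:euler}, Klingenberg, Kreml, M\'acha and Markfelder \cite{KKMM}, building on \cite{AKKMM}, proved that planar Riemann data have infinitely many admissible solutions as soon as the self-similar solution contains a shock. Later results on the barotropic system concern contact discontinuities \cite{KS}, \cite{Ho} and H\"older continuous solutions \cite{GK}.

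All these results use convex integration, and their solutions oscillate at every scale on an open set. They leave open whether uniqueness is restored by asking for bounded variation, or for a flow which is smooth apart from finitely many shocks and contact discontinuities. Elling \cite{El} gave numerical evidence that it is not. We are not aware of a proof for the system \eqref{eq:euler} away from vacuum. The existence theory for piecewise smooth flows, e.g. \cite{Ma}, \cite{Me86}, \cite{Ch89}, \cite{CS}, works with a wave pattern that is fixed in advance.

Gas dynamics suggests a place where two patterns compete. When two shocks cross symmetrically, or equivalently when a shock hits a wall, one sees either a \emph{regular reflection} or a \emph{Mach reflection}, see Figure \ref{fig}. It has been known since von Neumann \cite{vN} that in a certain range of parameters the algebraic jump relations allow both, and hysteresis between them is observed in experiments \cite{BD}. Rigorous results treat each pattern separately, see \cite{Ch89}, \cite{CF} for regular reflection and \cite{Ch08}, \cite{CDY} for the flow near the triple point of a Mach reflection. In this paper we prove that both patterns can solve the same Cauchy problem.

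\begin{theorem}\label{t:main}
Let $c_v\ge\frac32$. There is a steady admissible solution $\Ub$ of \eqref{eq:euler}, which is constant in four sectors separated by Lax shocks, with the following property. For every integer $m\ge1$ and every $\delta>0$ there are initial data $U^0$, whose four states and four shock curves differ from those of $\Ub$ by less than $\delta$ in $C^m$, such that \eqref{eq:euler}--\eqref{eq:entropy} has two piecewise $C^m$ solutions on $[0,1]\times\R^2$:
\begin{enumerate}[(i)]
\item a regular reflection, whose discontinuities at each time are four Lax shocks meeting at one point;
\item a Mach reflection, whose discontinuities at each time $t>0$ are five Lax shocks and two contact discontinuities, with two triple points.
\end{enumerate}
Both solutions are symmetric about the $x$-axis and equal $\Ub$ outside a bounded set.
\end{theorem}

\begin{theorem}\label{t:many}
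Let $c_v\ge\frac32$ and $m\ge1$. There are $T>0$ and piecewise $C^m$ initial data, periodic in $y$ and with Lax shocks as their only discontinuities, for which \eqref{eq:euler}--\eqref{eq:entropy} has uncountably many piecewise $C^m$ solutions on $[0,T]\times\R^2$.
\end{theorem}

\begin{remark}
The assumption $c_v\ge\frac32$ means $1<\gamma\le\frac53$, so it covers air and the monatomic gases. It is used only in Lemma \ref{l:strong}.
\end{remark}

\begin{figure}[hbt]
\centering
\begin{tikzpicture}[scale=0.9]
\draw[thick] (-2.4,1.7)--(0,0)--(3,1.4);
\draw[thick] (-2.4,-1.7)--(0,0)--(3,-1.4);
\node at (-1.8,0) {$0$}; \node at (0.1,1.1) {$1$}; \node at (2.2,0) {$2$};
\node at (-2.6,1.5) {$I$}; \node at (3.2,1.3) {$R$};
\begin{scope}[xshift=8cm]
\draw[thick] (-2.4,1.7)--(0,0.35)--(3,1.4);
\draw[thick] (-2.4,-1.7)--(0,-0.35)--(3,-1.4);
\draw[thick] (0,-0.35)--(0,0.35);
\draw[dashed] (0,0.35) .. controls (0.8,0.1) and (1.3,0) .. (2,0);
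\draw[dashed] (0,-0.35) .. controls (0.8,-0.1) and (1.3,0) .. (2,0);
\node at (-1.8,0) {$0$}; \node at (0.1,1.1) {$1$}; \node at (2.6,0) {$2$};
\node at (0.22,0) {\small $3$};
\node at (-2.6,1.5) {$I$}; \node at (3.2,1.3) {$R$};
\end{scope}
\end{tikzpicture}
\caption{The two solutions at a time $t>0$. The gas flows from left to right through the incident shock $I$ and the reflected shock $R$. The vertical segment is the Mach stem and the dashed curves are slip lines. Region 3 shrinks to a point as $t\to0$.}
\label{fig}
\end{figure}

The solution $\Ub$ satisfies von Neumann's condition: the pressure behind $R$ equals the pressure behind a normal shock in the incoming flow. A very thin layer of gas which has crossed a normal shock can therefore be inserted along the axis almost without disturbing the rest. The difficulty is to make this exact, since slip lines are at best neutrally stable and the whole structure emerges from a point. We never solve a free boundary problem for the slip lines. We prescribe the layer and compute the flow that produces it, going backwards through the shocks. This is possible because a Lax shock is a spacelike surface for the gas ahead of it. The procedure yields the Mach reflection and its initial data. The regular reflection is then obtained from these data by solving forward in time.

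Prescribing a front and computing the flow is the old inverse method of aerodynamics, and initial data are also obtained by going backwards in \cite{CDK}, \cite{CKMS}. Our treatment of the corner of the regular reflection, by a Taylor expansion and weighted estimates, follows M\'etivier \cite{Me86} and S.~Chen \cite{Ch89}.

Section \ref{s:prel} describes $\Ub$ and collects the tools from the theory of hyperbolic systems. In Section \ref{s:mach} we build the Mach reflection. In Section \ref{s:proof} we build the regular reflection and prove both theorems. Section \ref{s:conclude} discusses consequences and open questions.

\section{Preliminaries}\label{s:prel}

\subsection{Piecewise Smooth Solutions}

We write \eqref{eq:euler} as $\partial_tF_0(U)+\partial_xF_1(U)+\partial_yF_2(U)=0$. For $C^1$ solutions it is equivalent to a symmetric hyperbolic system $(S_0\partial_t+S_1\partial_x+S_2\partial_y)U=0$ in the variables $(p,u,v,s)$, with characteristics of constant multiplicity. A function $\sigma(t,\vx)$ is a \emph{time function} for $U$ if
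\[
\partial_t\sigma+\vv\cdot\Grad\sigma>c|\Grad\sigma|.
\]
The Cauchy problem with data on $\{\sigma=0\}$ is then well-posed on both sides. The time functions form a convex cone.

A surface $\{\sigma=0\}$, with the state $U^-$ ahead ($\sigma<0$) and $U^+$ behind ($\sigma>0$), is a \emph{Lax shock} if the Rankine--Hugoniot conditions hold, $\sigma$ is a time function for $U^-$, and $0<\partial_t\sigma+\vv^+\cdot\Grad\sigma<c^+|\Grad\sigma|$. Such a surface is characteristic for neither state. Near a given Lax shock the Rankine--Hugoniot conditions can therefore be solved for either state. In particular
\begin{equation}\label{eq:ahead}
U^-=\mathcal A(U^+,d\sigma)
\end{equation}
with an analytic map $\mathcal A$, and the result is again a Lax shock. A surface is a \emph{contact discontinuity} if $p^-=p^+$ and $\partial_t\sigma+\vv^\pm\cdot\Grad\sigma=0$ on it. We call the last equation, for a single state, the \emph{wall condition}.

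\begin{definition}
A bounded function $U$ on $[0,T]\times\R^2$, with $\vr$ and $p$ bounded away from zero, is a piecewise $C^m$ solution if a locally finite family of $C^m$ surface pieces, meeting along curves, divides $[0,T]\times\R^2$ into regions such that
\begin{itemize}
\item in each region $U$ solves \eqref{eq:euler} and is $C^m$ up to the boundary, including $t=0$;
\item each surface piece is a Lax shock or a contact discontinuity, or $U$ is continuous across it.
\end{itemize}
\end{definition}

Entropy increases across a Lax shock. Integration by parts thus shows that a piecewise $C^m$ solution is an admissible weak solution in the sense of \cite{KKMM}. It has locally bounded variation. We call $U$ \emph{symmetric} if $\vr,u,p$ are even in $y$ and $v$ is odd. A piecewise $C^m$ solution in $\{y\ge0\}$ with $v=0$ on the axis extends to a symmetric one in the plane.

\subsection{The von Neumann Configuration}\label{ss:vN}

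Put $\nu=\frac{\gamma-1}{\gamma+1}$ and $\tau=1/\vr$. Our assumption on $c_v$ reads $\nu\le\frac14$. Across a stationary Lax shock the tangential speed $w$ is continuous, $p^+>p^-$, and the normal speeds $N^\pm>0$ satisfy
\begin{equation}\label{eq:oblique}
\frac{N^+}{N^-}=\frac{\tau^+}{\tau^-}=\frac{p^-+\nu p^+}{p^++\nu p^-},\qquad (1-\nu)(N^-)^2=\tau^-(p^++\nu p^-).
\end{equation}
These conditions are also sufficient. The flow is turned by the angle $\vartheta$ with $\tan\vartheta=(N^--N^+)w/(w^2+N^-N^+)$. For fixed $U^-$ the possible states $U^+$ form a curve, the \emph{shock polar} of $U^-$.

The following family is classical \cite{vN}. For $0<\xi<1$ set
\[
a=1+\nu,\qquad A=1+\nu\xi,\qquad B=\xi+\nu,\qquad C=(1-\nu)(1-\xi)+\nu B,
\]
and let $z$ be the positive root of
\begin{equation}\label{eq:z}
\Pi(z):=z^2-\Big(\gamma\nu+\frac{(1-\xi)^2}{B}\Big)z-\gamma B=0.
\end{equation}
Let $\Ub_0$ have $\tau_0=1$, $p_0=\xi$ and velocity $(u_0,0)$, where $u_0>0$ and $(1-\nu)u_0^2=A+z$. The incident shock is the ray
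\[
I=\{x=-y\cot\omega_I,\ y>0\},\qquad \tan\omega_I=\sqrt{A/z}.
\]
By \eqref{eq:oblique} the state $\Ub_1$ behind it has $p_1=1$ and $\tau_1=B/A$. The flow is turned towards the axis by an angle $\vartheta_I$. A second shock raising the pressure to $p_2=1+z$ has $(1-\nu)w^2=(1-\xi)((1-\nu)z-B)/A$ and turns the flow by an angle $\vartheta_R$. From \eqref{eq:oblique},
\[
\tan^2\vartheta_I=\frac{(1-\nu)^2(1-\xi)^2z}{A(z+B)^2},\qquad
\tan^2\vartheta_R=\frac{(1-\nu)^2(1-\xi)Bz^2((1-\nu)z-B)}{(z+a)(Cz+B^2)^2}.
\]
Multiplying out, one checks the polynomial identity
\[
ABz(z+B)^2\big((1-\nu)z-B\big)-(1-\xi)(z+a)(Cz+B^2)^2=(1-\nu)B(Az+B^2)(z+1-\xi)\,\Pi(z).
\]
So \eqref{eq:z} gives $w^2>0$ and $\vartheta_R=\vartheta_I$. Hence there is a Lax shock
\[
R=\{x=y\cot\omega_R,\ y>0\},\qquad 0<\omega_R<\tfrac\pi2,
\]
from $\Ub_1$ to a state $\Ub_2$ with velocity $(u_2,0)$ and pressure $p_2$. Symmetric extension yields the steady solution $\Ub$. It depends analytically on $\xi\in(0,1)$.

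Since $(1-\nu)u_0^2=p_2+\nu p_0$, the stationary normal shock $\{x=0\}$ leads from $\Ub_0$ to a state $\Ub_3$ \emph{with the same pressure} $p_2$. We denote its velocity by $(b,0)$, $b>0$.

\begin{lemma}\label{l:strong}
If $\xi$ is small enough, then
\begin{enumerate}[(a)]
\item $u_2-b>c_2$, so that $x-bt$ and $x$ are time functions for $\Ub_2$;
\item along the shock polar of $\Ub_1$ one has $d\vartheta/dp>0$ at $\Ub_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quantities involved are continuous up to $\xi=0$, so let $\xi=0$. Then $z>1/\nu\ge4$, $\tau_1=\nu$ and $b=\nu u_0\le u_0/4$. The ratio $\kappa=\tau_2/\tau_1$ satisfies
\[
\kappa=\frac{a+\nu z}{a+z}\le\frac{1+5\nu}{5+\nu}\le\frac37 .
\]
We have $c_2^2=\gamma p_2\tau_2=a\nu\kappa u_0^2<u_0^2/4$. Bernoulli's law gives $u_2^2=(1-(1-\nu^2)\kappa)u_0^2>\frac47u_0^2$. Thus $u_2>\frac34u_0>b+c_2$.

Let $Q=|\vv_1|^2/\tau_1$. As a function of the pressure $1+z$ behind the shock, the polar of $\Ub_1$ is
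\[
\tan\vartheta=\frac{z}{Q-z}\sqrt{\frac{(1-\nu)Q-a-z}{z+a}}.
\]
At $\Ub_2$ we have $(1-\nu)Q-a-z=(\nu^{-1}-1)z-1>z$. The logarithmic derivative of the right-hand side therefore exceeds $\frac1z-\frac1{2z}-\frac1{2z}=0$.
\end{proof}

\subsection{Correction of Approximate Solutions}\label{ss:corr}

Shocks in an ideal gas are uniformly stable \cite{Ma}. We need this for other time functions than $t$, so we recall the computation.

\begin{lemma}\label{l:lop}
Linearize \eqref{eq:euler} and the Rankine--Hugoniot conditions behind a planar Lax shock, keeping the state ahead fixed. This problem satisfies the uniform Lopatinskii condition with respect to every affine time function $\sigma$ of the state behind.
\end{lemma}

\begin{proof}
Choose a frame in which the shock is $\{x=0\}$ and the velocities are $(u^-,0)$ ahead and $(u,0)$ behind. Let $M^->1>M$ be the Mach numbers and $c_*^2=c^2-u^2$. The Cauchy--Schwarz inequality gives $\partial_t\sigma>c_*|\partial_y\sigma|$. So we have to consider modes $e^{\alpha t+\beta y}$ with ${\rm Re}\,\alpha\ge c_*|{\rm Re}\,\beta|$ and $(\alpha,\beta)\ne0$. Put $\Lambda=\sqrt{\alpha-c_*\beta}\sqrt{\alpha+c_*\beta}$. Both square roots have arguments in $[-\frac\pi4,\frac\pi4]$, which implies ${\rm Re}(\alpha\overline\Lambda)\ge0$.

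The stable subspace is spanned by the entropy and vorticity modes, proportional to $e^{-\alpha x/u}$, and by the acoustic mode, proportional to $e^{-(c\Lambda-u\alpha)x/c_*^2}$. It is the kernel of the nonzero linear form
\[
\alpha\,\delta u-u\beta\,\delta v-\Lambda\,\delta p/(\vr c).
\]
By continuity this also holds where modes coincide. By \eqref{eq:oblique}, a unit displacement of the front produces
\[
\delta p=-2(1-\nu)\vr u\alpha,\qquad \delta u=(1-\nu)\big(1+(M^-)^{-2}\big)\alpha,\qquad \delta v=(u^--u)\beta,
\]
and $u(u^--u)=(1-\nu)c_*^2$. The Lopatinskii determinant is therefore $(1-\nu)\big(\Lambda^2+2M\alpha\Lambda+(M^-)^{-2}\alpha^2\big)$. It can vanish only if ${\rm Re}(\alpha\overline\Lambda)<0$ or $\alpha=\Lambda=0$. Both cases are excluded.
\end{proof}

We use the following known linear theory. Let $L$ be the symmetric Euler operator of a given flow, written in coordinates in which a time function $\sigma$ is one coordinate and the domain is the whole space or a half-space $\{\zeta>0\}$. The boundary is of one of two kinds.
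\begin{itemize}
\item A \emph{wall}. The given flow satisfies the wall condition, and the unknown $w$ has zero normal velocity.
\item A \emph{shock}, seen from behind. The boundary condition $\mathcal B(w,\psi)=g$ is the linearized condition of Lemma \ref{l:lop}, and the displacement $\psi$ of the front is an additional unknown.
\end{itemize}
On $\{\sigma\le\sigma_1\}$ let $\|w\|_{n}=\sum_{|\alpha|\le n}\lambda^{n-|\alpha|}\|e^{-\lambda\sigma}\partial^\alpha w\|_{L^2}$, and let $|\cdot|_n$ be the same norm on the boundary. Near a wall we use the usual anisotropic norm of $H^n_*$, in which $\zeta\partial_\zeta$ counts as one derivative and $\partial_\zeta$ as two.

\begin{propo}\label{p:linear}
Let $n$ be large and even. Assume that the coefficients are sufficiently close to those of a constant flow, the difference being the sum of a term small in $C^{n}$ and a term small in the unweighted norm of order $n$. There are $\lambda_0$ and $C$ such that for $\lambda\ge\lambda_0$ and data vanishing in the past, the problem $Lw=f$ with the above boundary condition has a unique solution vanishing in the past, and
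\begin{equation}\label{eq:est}
\lambda\|w\|_n^2+|w|_n^2+|\psi|_{n+1}^2\le C\big(\lambda^{-1}\|f\|_n^2+|g|_n^2\big).
\end{equation}
The boundary terms are present only for a shock. The estimate also holds with $0$ in place of $n$. If the problem is well-posed in this sense for all convex combinations of $\sigma$ and another time function $\sigma'$, then the solution vanishes in $\{\sigma'<0\}$ whenever the data do.
\end{propo}

For shocks see \cite{Ma}, \cite{Me01}, \cite{BS}. For walls see \cite{Gu}, \cite{Se}. The last assertion is the finite speed of propagation, see \cite[Chapter 7]{CP}. By Lemma \ref{l:lop} it applies to any fixed time function of the constant flow.

We now fix a convention. Our construction depends on a large even integer $k$ and on a parameter $\ep\to0$. The letter $r$ denotes an integer which may decrease from line to line but tends to infinity with $k$. A function is \emph{small} if its support lies in a bounded set independent of $\ep$ and it tends to zero in $C^r$ as $\ep\to0$. A \emph{small perturbation} of a constant or affine function differs from it by a small function. To vanish \emph{to high order} means to vanish to order $r$. Small functions are extended across hypersurfaces by higher order reflection and a cut-off.

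The Cauchy problem with a small perturbation of a constant state as data, on a small perturbation of a level plane of a time function, is solvable up to any fixed distance. By finite speed of propagation the solution is a small perturbation of the constant on the whole slab $\{|t|\le3\}$. We cut it off to the constant for larger $|t|$.

\begin{lemma}\label{l:corr}
Consider a constant flow in the whole space, along a flat wall, or behind a planar Lax shock, with an affine time function $\sigma$. Let $U^a$ be a small perturbation of the flow. Let the wall, or the front $\ph^a$ and the state ahead, be small perturbations too, and let $U^a$ satisfy the wall condition if there is a wall. Let $f$ and $g$ be small and vanish for $\sigma\le\sigma_0$.

Then for any $\sigma_1$ there are $w$ and $\psi$, small on $\{\sigma\le\sigma_1\}$ and zero for $\sigma\le\sigma_0$, such that replacing $(U^a,\ph^a)$ by $(U^a+w,\ph^a+\psi)$ preserves the wall condition, lowers the residual of the equations by $f$, and lowers the residual of the Rankine--Hugoniot conditions by $g$. Here states and residuals are taken in coordinates which flatten the boundary. The correction spreads from the supports of $f$ and $g$ as in Proposition \ref{p:linear}.
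\end{lemma}

\begin{proof}
Write the flattened equations as $L(U,\ph)U=0$ and the jump conditions as $\mathcal R(U,\ph)=0$. Starting from zero, put $(U^i,\ph^i)=(U^a+w^i,\ph^a+\psi^i)$ and solve
\begin{equation}\label{eq:iter}
\begin{split}
L(U^i,\ph^i)w^{i+1}&=-f-\big(L(U^i,\ph^i)-L(U^a,\ph^a)\big)U^a,\\
\mathcal B(w^{i+1},\psi^{i+1})&=-g+\mathcal B(w^i,\psi^i)-\mathcal R(U^i,\ph^i)+\mathcal R(U^a,\ph^a).
\end{split}
\end{equation}
The coefficients and the right-hand sides involve only $w^i$, $\psi^i$ and $\nabla\psi^i$. Apart from $f$ and $g$, the right-hand sides consist of terms linear in these quantities with small coefficients, and of quadratic terms.

Fix $n$ and $\lambda$, and let $E_i^2$ be the left-hand side of \eqref{eq:est} for $(w^i,\psi^i)$. The spaces are algebras, so $E_{i+1}\le o(1)+\frac12E_i$ as $\ep\to0$, as long as $E_i$ is below a fixed constant. Hence $\sup_iE_i\to0$. The estimate of order $0$ shows in the same way that the iteration is a contraction. Its limit is the correction. The support properties hold for every iterate.
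\end{proof}

In the whole space the lemma holds equally in the direction of decreasing $\sigma$.

\subsection{Formal Solutions along a Curve}\label{ss:formal}

Linearize the steady Euler system at a constant supersonic state with flow angle $\theta$ and Mach angle $\mu=\arcsin(c/|\vv|)$. The solutions which are homogeneous polynomials of degree $j\ge0$ in $\vx$ form a four-dimensional space. They are
\begin{equation}\label{eq:waves}
\ell_-(\vx)^je_-+\ell_0(\vx)^je_0+\ell_+(\vx)^je_+ ,
\end{equation}
where the linear forms $\ell_-,\ell_0,\ell_+$ vanish on the lines with angles $\theta-\mu$, $\theta$, $\theta+\mu$. Each acoustic vector $e_\pm$ ranges over a one-dimensional space, on which $\delta p$ is a coordinate and $\vr|\vv|^2\delta\theta=\pm\cot\mu\,\delta p$. The vector $e_0$ ranges over the plane $\delta p=\delta\theta=0$.

Consider now a problem for some unknown states and unknown shocks which issue from a given curve $\vx=\vx_0(t)$. It consists of \eqref{eq:euler}, the Rankine--Hugoniot conditions, and conditions on a given wall through the curve. Assume that the number of scalar jump and wall conditions equals four times the number of unknown states plus the number of shocks. Assume also that the values of the given states, the tangent plane of the wall and the velocity $\vx_0'$ are close, along the curve, to those of a steady piecewise constant solution.

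A \emph{formal solution of order $J$} consists of polynomials in $\vx-\vx_0(t)$, of degree $J$ for the states and $J+1$ for the shocks, with coefficients depending on $t$. They are required to satisfy \eqref{eq:euler} up to $O(|\vx-\vx_0|^J)$ and the other conditions up to $O(|\vx-\vx_0|^{J+1})$. The \emph{homogeneous problem of degree $j$} is the linearization of the steady problem with unperturbed data. In it the states are perturbed by \eqref{eq:waves} and the angle of each shock by a multiple of $|\vx|^j$.

\begin{lemma}\label{l:formal}
If the homogeneous problems of degrees $0,\dots,J$ have only the zero solution, then there is a unique formal solution of order $J$ whose terms of degree $0$ are close to the steady solution. Its coefficients at time $t$ are analytic functions of finitely many derivatives of the data at $(t,\vx_0(t))$.
\end{lemma}

\begin{proof}
The terms of degree $0$ are given by the implicit function theorem. Let $j\ge1$. We take as unknowns the terms of degree $j$ of the states and of the slopes of the shocks. We use the terms of degree $j-1$ of \eqref{eq:euler} and those of degree $j$ of the other conditions. Derivatives in $t$ at fixed $\vx-\vx_0(t)$ only fall on coefficients which are already known. Each state contributes $4(j+1)$ unknowns and $4j$ equations, so we get a square linear system. Its matrix is close to that of the homogeneous problem and hence invertible.
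\end{proof}

\section{The Mach Reflection}\label{s:mach}

\subsection{Ansatz}\label{ss:ansatz}

We prescribe the slip line $y=H(t,x)$ and the height $h(t)$ of the Mach stem by
\[
H(t,x)=\ep^{k-1}(bt-x)_+^k,\qquad h(t)=\ep^{k-1}(bt)^k.
\]
The incident and the reflected shock will be graphs $x=\ph_I(t,y)$ and $x=\ph_R(t,y)$ through the path $\Gamma=\{x=0,\ y=h(t)\}$ of the triple point. For $0\le t\le1$ and $y\ge0$ we set
\begin{equation}\label{eq:ansatz}
U^M=\begin{cases}
U_0&\text{if } x<\min\{0,\ph_I\},\\
U_1&\text{if } \ph_I<x<\ph_R,\\
U_2&\text{if } x>\max\{0,\ph_R\},\ y>H,\\
\Ub_3&\text{if } x>0,\ y<H,
\end{cases}
\end{equation}
and we extend $U^M$ symmetrically. The constant state $\Ub_3$ satisfies the wall condition on $y=H$, because $\partial_tH+b\,\partial_xH=0$. This section is devoted to the following result.

\begin{propo}\label{p:mach}
For all sufficiently small $\xi$ outside a countable set the following holds. There are small perturbations $U_0,U_1,U_2$ of $\Ub_0,\Ub_1,\Ub_2$, and small perturbations $\ph_I,\ph_R$ of $-y\cot\omega_I$ and $y\cot\omega_R$ which vanish at $y=h(t)$ for $|t|\le1$, such that
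\begin{enumerate}[(a)]
\item $U^M$ is a piecewise $C^r$ solution on $[0,1]\times\R^2$;
\item $U_0$ is a symmetric solution of \eqref{eq:euler} on $[0,1]\times\R^2$, and $U_1$ is a solution on $[-1,1]\times\R^2$;
\item for $-1\le t\le0$ the state $U_2$ solves \eqref{eq:euler} in $\{x>\ph_R,\ y>0\}$, has $v=0$ on the part $y=0$ of the boundary, and is connected to $U_1$ by a Lax shock on the part $x=\ph_R$.
\end{enumerate}
\end{propo}

We proceed as follows.
\begin{enumerate}
\item In Section \ref{ss:nondeg} we show that the shapes of the two shocks suffice to control the pressure and the flow direction on the slip line, to any order at $\Gamma$.
\item In Section \ref{ss:analytic} we find an analytic flow which has exactly the pressure $p_2$ on the slip line.
\item In Section \ref{ss:behind} we continue this flow beyond the end $x=bt$ of the slip line. This gives $U_2$.
\item In Section \ref{ss:front} we obtain $U_1$ and $U_0$ from Cauchy problems with data on the shocks.
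\end{enumerate}

\subsection{Non-Degeneracy}\label{ss:nondeg}

Consider the problem of Section \ref{ss:formal} with the unknown states $U_1,U_2$ and the unknown shocks $I,R$. The state ahead of $I$ is $\Ub_0$. On the wall we impose on $U_2$ both the wall condition and $p=p_2$. These are $4+4+2$ conditions, as required.

\begin{lemma}\label{l:nondeg}
For all $\xi\in(0,1)$ outside a countable set, the homogeneous problems of all degrees have only the zero solution.
\end{lemma}

\begin{proof}
Let $e$ be the tangent to the shock polar of $\Ub_0$ at $\Ub_1$, normalized by $\delta p=1$. Decompose $e=e_-+e_0+e_+$ as in \eqref{eq:waves} for the state $\Ub_1$. Let $d_i$ be the value of $\ell_i$ on the unit vector of $R$ divided by its value on the unit vector of $I$. The denominators are nonzero since $I$ is not characteristic.

The pressure and the flow angle behind $R$ are functions $p^+,\theta^+$ of the state ahead and of the angle $\omega$ of the shock. Define a linear form on perturbations of the state ahead, and numbers $D_j$, by
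\[
\mathcal L=\partial_\omega\theta^+\,d_Up^+-\partial_\omega p^+\,d_U\theta^+,\qquad
D_j(\xi)=d_-^j\mathcal L e_-+d_0^j\mathcal L e_0+d_+^j\mathcal L e_+ .
\]

\emph{Step 1: it suffices that $D_j\ne0$.} Let $W_1,W_2$ be the perturbations of the states in a solution of degree $j$. The conditions $\delta p=\delta\theta=0$ on the wall remove the acoustic part of $W_2$. Hence they hold on $R$ too, and this implies $\mathcal LW_1=0$ on $R$. On $I$ we have $W_1=\alpha|\vx|^je$ for some $\alpha\in\R$. By \eqref{eq:waves}, $W_1=\alpha|\vx|^j\sum_id_i^je_i$ on $R$. So $\alpha D_j=0$.

If $D_j\neq0$, then $W_1=0$. Both shocks are oblique, so the pressure behind each of them has a nonzero derivative with respect to its angle. Hence neither angle is perturbed. Thus $W_2=0$ on $R$, and so $W_2=0$.

\emph{Step 2: $D_j\neq0$ for $\xi$ close to $1$.} As $\xi\to1$, we have $z\to\gamma$, the squared Mach number of $\Ub_0$ tends to $(\gamma+3)/2$, the shock $I$ tends to the Mach line $\ell_-=0$, and $R$ tends to a normal shock. Thus $|d_-|\to\infty$, while $d_0$ and $d_+$ stay bounded and $\partial_\omega\theta^+$ stays away from zero. A shock polar has second order contact with the simple wave curve at its base point. Since $p_1-p_0=1-\xi$, this gives $e_0,e_+=O((1-\xi)^2)$.

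Fix $\Ub_0$ and let a state with pressure $p\in[p_0,p_1]$ move along its polar. Let $f(p)$ be the pressure behind the nearly normal shock which turns this state parallel to the axis. Then $\mathcal Le=\partial_\omega\theta^+f'(p_1)$. Von Neumann's condition says that $f(p_0)=f(p_1)$. By \eqref{eq:oblique},
\[
f(p)=(1-\nu)\vr|\vv|^2-\nu p-(1-\nu)\vr w^2,
\]
where the tangential speed $w$ vanishes at $p=p_0$. Along the simple wave curve the entropy and the Bernoulli constant are fixed. There $d(\vr|\vv|^2)/dp=M^2-2$, and the Mach number $M$ has a negative derivative in $p$. Hence $f''(p_0)\le(1-\nu)\,dM^2/dp<0$, uniformly for $\xi$ near $1$. By Taylor's formula,
\[
f'(p_1)=\tfrac12f''(p_0)(1-\xi)+O((1-\xi)^2).
\]
So $|\mathcal Le_-|$ is bounded below by a positive multiple of $1-\xi$, and the first term of $D_j$ dominates the other two.

Each $D_j$ is analytic on $(0,1)$ and not identically zero. It has therefore at most countably many zeros.
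\end{proof}

From now on $\xi$ is fixed so that Lemmas \ref{l:strong} and \ref{l:nondeg} apply. This fixes $\Ub$.

\subsection{An Analytic Flow along the Slip Line}\label{ss:analytic}

In this subsection we take $\ep=1$ and put $\widetilde H=(bt-x)^k$.

\begin{lemma}\label{l:analytic}
Near the origin there are analytic solutions $V_1,V_2$ of \eqref{eq:euler} and analytic surfaces $x=\ph_I$, $x=\ph_R$ through $\Gamma$, whose values and tangent planes at the origin are those of $\Ub$, such that
\begin{enumerate}[(a)]
\item $V_2$ satisfies the wall condition and $p=p_2$ on $y=\widetilde H$;
\item $V_1=\mathcal A(V_2,d(x-\ph_R))$ on $x=\ph_R$;
\item $\mathcal A(V_1,d(x-\ph_I))=\Ub_0+O(|y-h(t)|^{k+1})$ on $x=\ph_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\nabla\widetilde H(0)=0$ and $h'(0)=0$, Lemmas \ref{l:formal} and \ref{l:nondeg} give a formal solution of order $k$ along $\Gamma$, with the wall $y=\widetilde H$. It is analytic in $t$ near $0$. We take its shocks as $\ph_I$ and $\ph_R$.

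To construct $V_2$ we use the variables $(t,x,\eta)$, $\eta=y-\widetilde H$, and the unknowns
\[
p,\qquad \tilde v=v-\partial_t\widetilde H-u\,\partial_x\widetilde H,\qquad q=u+\frac{p-p_2}{\vr_2u_2},\qquad s.
\]
Up to undifferentiated terms, and terms whose coefficients vanish for the state $\Ub_2$ at the origin, \eqref{eq:euler} reads
\begin{equation}\label{eq:goursat}
\begin{aligned}
\partial_\eta p&=-\vr_2(\partial_t+u_2\partial_x)\tilde v, &\qquad u_2\partial_xq&=-\partial_tu,\\
\partial_\eta\tilde v&=-\partial_xu-(\gamma p_2)^{-1}(\partial_t+u_2\partial_x)p, & u_2\partial_xs&=-\partial_ts.
\end{aligned}
\end{equation}
We prescribe $p=p_2$ and $\tilde v=0$ on $\eta=0$. On $x=0$ we prescribe for $q$ and $s$ the values of the formal solution. This Goursat problem is solved by the classical method of majorants, as follows.

After subtracting the data, it takes the form
\[
\partial_{l(i)}w_i=\sum_{j,l}a_{ijl}(Z,w)\,\partial_lw_j+b_i(Z,w),\qquad w_i=0\ \text{ on } Z_{l(i)}=0,
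\]
with $Z=(t,x,\eta)$ and analytic coefficients. By \eqref{eq:goursat} we can choose weights $0<\kappa_t\ll\kappa_x\ll\kappa_\eta$ with $\sum_{j,l}|a_{ijl}(0)|\kappa_l\le\frac12\kappa_{l(i)}$ for each $i$. Put $\zeta=\kappa\cdot Z$. Suppose that all $w_j$ are majorized by a power series $\Phi(\zeta)$ with $\Phi(0)=0$. For a constant $C$ depending only on the coefficients, the $i$-th right-hand side is then majorized by
\[
\kappa_{l(i)}\Big[\Big(\frac12+\frac{C(\zeta+\Phi)}{1-C(\zeta+\Phi)}\Big)\Phi'+\frac{C}{1-C(\zeta+\Phi)}\Big].
\]
This equals $\partial_{l(i)}\Phi(\zeta)$ if $\Phi'=2C/(1-3C(\zeta+\Phi))$. The solution $\Phi$ of this equation is analytic and has nonnegative coefficients. Integrating the right-hand sides thus maps the set of power series majorized by $\Phi$ into itself. For coefficientwise convergence this set is compact and convex and the map is continuous. A fixed point is the required solution $V_2$.

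The Taylor polynomial of $V_2$ along $\Gamma=\{x=\eta=0\}$ is the formal state 2. Indeed, both are formal solutions of the Goursat problem. These are unique as in Lemma \ref{l:formal}: a polynomial \eqref{eq:waves} with $\delta p=\delta v=0$ on $y=0$ and $\delta q=\delta s=0$ on $x=0$ vanishes.

Finally we define $V_1$ by the Cauchy--Kovalevskaya theorem with the data (b). Since the surface is not characteristic, the Taylor polynomial of $V_1$ along $\Gamma$ is the formal state 1. This gives (c).
\end{proof}

We now replace $V_i(t,\vx)$ by $V_i(\ep t,\ep\vx)$, and $\ph(t,y)$ by $\ep^{-1}\ph(\ep t,\ep y)$ for both shocks. The wall becomes $y=\ep^{k-1}(bt-x)^k$. As $\ep\to0$, the new functions are defined on any given bounded set and converge there with all derivatives to those describing $\Ub$.

Fix a large $K$. We write each $\ph$ as $y-h(t)$ times a function, and cut this function off to its limiting constant outside $\{|t|,|y|\le K\}$. We cut off $h$ for $|t|>K$ and $H$ for $bt-x>2K$. Since $k$ is even, we have for all $t$
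\begin{equation}\label{eq:sign}
h(t)\ge0,\qquad \ph_I(t,y)\ge0\iff y\le h(t).
\end{equation}

\subsection{The Flow behind the Reflected Shock}\label{ss:behind}

The true wall $y=H$ is of class $C^{k-1}$. It agrees with the analytic wall for $x\le bt$ and with the axis for $x\ge bt$. Cut $V_2$ off to $\Ub_2$ outside $\{|t|\le3,\ |\vx|\le K\}$. Subtract from its component $v$ the defect in the wall condition on $y=H$, multiplied by a cut-off function of $y$. The result $U^a$ is a small perturbation of $\Ub_2$ which satisfies the wall condition. It equals $V_2$ in $\{x\le bt,\ |t|\le3,\ |\vx|\le K\}$, so its residual vanishes there.

Let $f$ be this residual times a function of $t$ which is supported in $(-3,3)$ and equals $1$ on $[-2,2]$. Lemma \ref{l:corr} with $\sigma=t$ gives a solution $U_2=U^a+w$ of \eqref{eq:euler} in $\{y>H,\ |t|\le2\}$ which satisfies the wall condition.

By Lemma \ref{l:strong}(a), $x-bt$ is a time function. So the part of $f$ in $\{x\ge bt\}$ has no influence on $\{x<bt\}$. The part in $\{|\vx|\ge K\}$ does not reach $\{|\vx|\le K/2\}$ if $K$ is large. Hence
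\begin{equation}\label{eq:same}
U_2=V_2\qquad\text{in }\{x\le bt,\ y\ge H,\ |t|\le2,\ |\vx|\le K/2\}.
\end{equation}
In particular $U_2$ has the pressure $p_2$ on $\{y=H,\ 0\le x\le bt,\ t\le1\}$. This surface is therefore a contact discontinuity between $U_2$ and $\Ub_3$. We extend $U_2$ to a small perturbation of $\Ub_2$ on $\R^3$.

\subsection{The Flows ahead of the Shocks}\label{ss:front}

The function $x-\ph_R$ is a time function for states near $\Ub_1$. We define $U_1$, on both sides of the surface $x=\ph_R$, as the solution with the Cauchy data $\mathcal A(U_2,d(x-\ph_R))$. Then this surface is a Lax shock between $U_1$ and $U_2$. For $-1\le t\le0$ we have $|\ph_R(t,0)|\le Ch(t)\le b|t|$, so the wall is flat behind the shock. This proves Proposition \ref{p:mach}(c).

By \eqref{eq:same} the Cauchy data of $U_1$ and $V_1$ agree for $y\ge h(t)$ near every point of $\Gamma$ with $0<t\le1$. Hence $U_1-V_1$ vanishes to high order on this part of $\Gamma$. By Lemma \ref{l:analytic}(c), so does the function
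\[
G(t,y)=\mathcal A\big(U_1,d(x-\ph_I)\big)\big|_{x=\ph_I}-\Ub_0 .
\]
Therefore $G\,\mathbf 1_{\{y>h(t)\}}$ is small on $[0,1]\times\R$. Reflecting in $t$ at fixed $y-h(t)$, we extend it to a small function $\widetilde G$ on $\R^2$ which vanishes for $y\le h(t)$.

Let $V$ be the solution with the Cauchy data $\Ub_0+\widetilde G$ on $x=\ph_I$. Both $x-\ph_I$ and $x$ are time functions for states near $\Ub_0$. So the value of $V$ at a point with $0\le x\le\ph_I$ depends only on the data in $\{x\ge0\}$. These data are constant by \eqref{eq:sign}. Thus
\begin{equation}\label{eq:const}
V=\Ub_0\qquad\text{in }\{0\le x\le\ph_I(t,y)\}.
\end{equation}
This set is the closure of its interior and contains $\{x=0,\ y\le h(t)\}$. In particular $V-\Ub_0$ vanishes to high order on the line $x=y=0$.

It remains to make the flow symmetric without changing it on the shocks. Choose $0<\kappa<\tan\omega_I$ such that $x\pm y/\kappa$ are still time functions for $\Ub_0$. Let $\chi$ be smooth, with $\chi=0$ on $[0,\kappa/2]$ and $\chi=1$ on $[\kappa,\infty)$. In $\{x<0\}$ let $U^a$ be the symmetric function with
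\[
U^a=\Ub_0+\chi(y/|x|)\,(V-\Ub_0)\qquad\text{for }y\ge0.
\]
Because of the vanishing on $x=y=0$, it is a small perturbation of $\Ub_0$ up to $x=0$. For $|t|\le3$ its residual is supported in the wedge $\{|y|\le-\kappa x\}$. Cut off in $t$ as before and extended by zero to $x>0$, this residual is a small function $f$.

We remove $f$ by Lemma \ref{l:corr}, in the direction of decreasing $x$. The correction is symmetric by uniqueness. It is supported in the same wedge, since $x\pm y/\kappa$ are time functions. We obtain a symmetric solution $U_0$ in $\{x\le0,\ 0\le t\le1\}$ which equals $V$ for $y\ge\kappa|x|$. This region contains the incident shock $\{x=\ph_I,\ y\ge h\}$ and the upper half $\{x=0,\ 0\le y\le h\}$ of the Mach stem.

On the incident shock $U_0=\Ub_0+G$, so it is a Lax shock from $U_0$ to $U_1$. On the Mach stem $U_0=\Ub_0$ by \eqref{eq:const}, so it is the normal shock leading to $\Ub_3$. All interfaces of \eqref{eq:ansatz} have now been checked, and $v=0$ on the axis. This proves Proposition \ref{p:mach}(a).

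Finally we extend $U_0(0,\cdot)$ to a symmetric small perturbation of $\Ub_0$ on $\R^2$ and solve forward in $t$. Since $x$ is a time function, this does not change $U_0$ in $\{x\le0\}$. This gives (b) and completes the proof of Proposition \ref{p:mach}.

\section{Proofs of Theorems \ref{t:main} and \ref{t:many}}\label{s:proof}

\subsection{Continuation of a Reflected Shock}\label{ss:attached}

Let $U^-$ be a small perturbation of $\Ub_1$, let $P(t)$ be small, and put $\tilde x=x-P(t)$. We look for a flow $U$ and a shock $y=\beta(t,\tilde x)$ with $\beta(t,0)=0$ such that
\begin{equation}\label{eq:attached}
\begin{cases}
U\text{ solves \eqref{eq:euler}}&\text{in }\{\tilde x>0,\ 0<y<\beta\},\\
v=0&\text{on }\{\tilde x>0,\ y=0\},\\
U^-,U\text{ satisfy the Rankine--Hugoniot conditions}&\text{on }\{\tilde x>0,\ y=\beta\}.
\end{cases}
\end{equation}

\begin{propo}\label{p:attached}
A solution of \eqref{eq:attached} for $-1\le t\le0$ which is a small perturbation of $(\Ub_2,\tilde x\tan\omega_R)$ extends to such a solution for $-1\le t\le1$.
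\end{propo}

\begin{proof}
\emph{Step 1: the formal solution.} There are one unknown state, one shock and $4+1$ conditions. Consider the homogeneous problem of degree $j$. For $\Ub_2$ we may take $\ell_\pm=x\sin\mu\mp y\cos\mu$. The condition $\delta\theta=0$ on the wall shows that, up to positive factors,
\[
\delta p=\alpha(\ell_+^j+\ell_-^j),\qquad\delta\theta=\alpha(\ell_+^j-\ell_-^j)
\]
for some $\alpha\in\R$. The Lax condition gives $\omega_R<\mu$. So on $R$ we have $0<\ell_+<\ell_-$ and $\delta p\,\delta\theta\le0$. By Lemma \ref{l:strong}(b), $\delta\theta$ is a positive multiple of $\delta p$ there. Hence $\alpha=0$, the shock is not perturbed, and the solution vanishes.

Lemma \ref{l:formal} gives a formal solution of any order $J$ along $\{\tilde x=y=0\}$, provided $k$ is large. For $t\le0$ it is the Taylor polynomial of the given solution, by uniqueness.

Extend the given solution to all $t$ by reflection at fixed $(\tilde x,y)$. For $t>0$ add the difference between the formal solution and the Taylor polynomial of this extension, times a cut-off function. We obtain a small perturbation $(U^a,\beta^a)$ with $v=0$ on the wall and $\beta^a(t,0)=0$. Its residuals vanish for $-1\le t\le0$, and they vanish to order $J$ at $\tilde x=0$ for $0\le t\le 2$.

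\emph{Step 2: passage to a strip.} Put
\[
X=\log\tilde x,\qquad Y=y/\beta,\qquad \ph=\beta/\tilde x,\qquad D=e^X\partial_t,\qquad \widetilde S=S_1-P'S_0.
\]
In $\{0<Y<1\}$ the equations become
\[
L(U,\ph)U:=\ph S_0DU+\ph\widetilde S\partial_XU+\big(S_2-Y(\ph+\partial_X\ph)\widetilde S-Y(D\ph)S_0\big)\partial_YU=0.
\]
The boundary conditions are $v=0$ on $Y=0$ and
\[
\mathcal R(U,\ph):=(D\ph)[F_0]+(\ph+\partial_X\ph)[F_1-P'F_0]-[F_2]=0\qquad\text{on }Y=1,
\]
where brackets denote jumps. By Lemma \ref{l:strong}(a) the matrix $\widetilde S$ is positive definite, and we use $X$ as time.

We work in $\{X\le X_1\}$ with $X_1$ large. We define the norms of Section \ref{ss:corr} with the weight $e^{-\lambda X}$, the derivatives $D,\partial_X,\partial_Y$ and the measure $e^{-X}dt\,dX\,dY$. Let $\mathcal B(w,\psi)$ be the linearization of $\mathcal R$ at the steady solution, without the undifferentiated term $\psi[F_1]$.

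\emph{Step 3: the linear problem.} Cover the strip, with bounded overlap, by cells
\[
|X-X_i|<d,\qquad |Y-Y_i|<d,\qquad |t-t_i|<d\,e^{X_i},
\]
where $d>0$ is small and fixed. In each cell use $e^{-X_i}(t-t_i)$ in place of $t$. The problem is then close to one with constant coefficients: the wall problem for $\Ub_2$, the problem behind $R$, or a symmetric hyperbolic system without boundary. By Lemma \ref{l:lop}, Proposition \ref{p:linear} applies with constants independent of the cell. Let $\mathcal S_i$ be the solution operators, after extension of the coefficients outside the cells.

Take a partition of unity $\chi_i$ and cut-off functions $\tilde\chi_i$, equal to $1$ on the support of $\chi_i$, all with uniformly bounded derivatives in the rescaled variables. The commutators of $L$ and $\mathcal B$ with these functions contain no derivatives of $w$ or $\psi$. As operators from the norm on the left of \eqref{eq:est} to the norm on the right they are $O(\lambda^{-1})$. Summing the local estimates we get \eqref{eq:est} on the strip for large $\lambda$.

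For the same reason $\sum_i\tilde\chi_i\mathcal S_i\chi_i$ is a right inverse up to an error $O(\lambda^{-1})$, which a Neumann series removes. Since $t$ is a time function too, each $\mathcal S_i$ preserves the property of vanishing for $t\le0$. So does the solution operator on the strip.

\emph{Step 4: the nonlinear problem.} Choose $n$, then $\lambda\ge n$ as large as required, and then $J\ge\lambda+1$. For large $k$ there is enough regularity for these choices. Let $f,g$ be the residuals of $(U^a,\beta^a/\tilde x)$, set to zero for $t\le0$ and cut off for $t>1$. They are $o(1)e^{JX}$ with their derivatives, so their weighted norms tend to zero with $\ep$.

The weight is bounded below on $\{X\le X_1\}$, so the weighted norms control the unweighted ones. The iteration \eqref{eq:iter} therefore converges as in Lemma \ref{l:corr}. The only new term is $\psi^i[F_1]$, which is absorbed because $|\psi|_n\le\lambda^{-1}|\psi|_{n+1}$. The correction $(w,\psi)$ vanishes for $t\le0$. By finite speed of propagation it vanishes for $t\le1$ and $\tilde x$ beyond a constant independent of $X_1$.

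By Sobolev embedding in the cells, $w$, $\psi$ and their derivatives in $D,\partial_X,\partial_Y$ up to order $n/2-2$ are $o(1)\tilde x^\lambda$. Each derivative in $(t,x,y)$ costs one factor $\tilde x^{-1}$. Thus the solution is a small perturbation in the original variables, up to the corner.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

We take the Mach reflection $U^M$ of Proposition \ref{p:mach} and put $U^0=U^M(0,\cdot)$. Since $h(0)=0$, region 3 is empty at $t=0$. In $\{y>0\}$ the data consist of $U_0,U_1,U_2$, separated by the two curves $x=\ph_I(0,y)$ and $x=\ph_R(0,y)$ through the origin. We construct a regular reflection with these data.

First we continue the incident shock down to the axis. For $0\le t\le1$ let $g_0(t,y)$ be the residual of the Rankine--Hugoniot conditions between $U_0$ and $U_1$ on the entire surface $x=\ph_I$. It is small and vanishes for $y\ge h(t)$. In particular it vanishes to high order at $t=y=0$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$, and put
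\[
g=\chi(y/t)\,g_0\quad\text{for }t>0,\qquad g=0\quad\text{for }t\le0.
\]
This function is supported in $\{-t\le y\le h(t),\ t\ge0\}$. It is small because of the vanishing at the origin.

Apply Lemma \ref{l:corr} behind the incident shock, with $\sigma=t$, $f=0$ and this $g$. We get small perturbations $U_1'$ and $\ph_I'$ which equal $U_1$ and $\ph_I$ for $t\le0$. For $0\le t\le1$, the state $U_1'$ solves \eqref{eq:euler} in $\{x>\ph_I'\}$, and $\{x=\ph_I',\ y\ge0\}$ is a Lax shock from $U_0$ to $U_1'$. We extend $U_1'-U_1$ across this surface by reflection in $x$, so that it still vanishes for $t\le0$.

Next we attach the reflected shock. Let
\[
P(t)=\ph_R(t,0)\quad\text{for }t\le0,\qquad P(t)=\ph_I'(t,0)\quad\text{for }t\ge0.
\]
Both expressions vanish to high order at $t=0$, so $P$ is small. By Proposition \ref{p:mach}(c), the state $U_2$ and the surface $x=\ph_R$ solve \eqref{eq:attached} with $U^-=U_1'$ for $-1\le t\le0$. Proposition \ref{p:attached} continues them to a state $U_2'$ and a shock $x=\ph_R'(t,y)$ with $\ph_R'(t,0)=\ph_I'(t,0)$ for $0\le t\le1$. For $y\geq0$ we set
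\[
U^R=\begin{cases}
U_0&\text{if }x<\ph_I',\\
U_1'&\text{if }\ph_I'<x<\ph_R',\\
U_2'&\text{if }x>\ph_R',
\end{cases}
\]
and we extend symmetrically. Both $U_0$ and $U_2'$ have $v=0$ on the axis. Hence $U^R$ is a piecewise $C^r$ solution, and $U^R(0,\cdot)=U^0$.

The values of $U^R$ are close to $\Ub_0$, $\Ub_1$, $\Ub_2$ or the mirror image of $\Ub_1$. All of these differ from $\Ub_3$, in pressure or, by Lemma \ref{l:strong}(a), in velocity. But $U^M=\Ub_3$ on a nonempty open set at each time $t>0$. So the two solutions differ at every positive time. We choose $k$ so large that $r\ge m$ throughout, and then $\ep$ small. This proves Theorem \ref{t:main}. \qed

\subsection{Proof of Theorem \ref{t:many}}

We first construct a periodic solution which contains infinitely many exact copies of the centre of $\Ub$. Let $d(y)={\rm dist}(y,2\mathbb Z)$. Choose smooth functions $g_I,g_R$ on $[0,2]$ with $g_I<0<g_R$ in $(0,2)$, which equal $-d\cot\omega_I$ and $d\cot\omega_R$ near the end points.

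Behind the surface $x=g_R(y)+t\,\alpha_R(y)$ we put the constant state $\Ub_2$. We choose $\alpha_R$ so that at $t=0$ the Mach number of the normal velocity relative to this surface has the same value as behind $R$. Then $\alpha_R=0$ near the end points. By \eqref{eq:oblique}, for small $|t|$ there is a smooth state on the surface which makes it a Lax shock. With this state as Cauchy data we get a smooth solution near the initial curve. It equals $\Ub_1$ near $(0,0)$ and its mirror image near $(0,2)$. We extend its values at $t=0$ smoothly to a neighbourhood of $\{g_I\le x\le g_R,\ 0\le y\le2\}$, with positive density and pressure, and solve for a short time. By local uniqueness the solution is not changed near the shock.

We repeat this with the surface $x=g_I(y)+t\,\alpha_I(y)$, using the flow just constructed as the state behind and the normal Mach number behind $I$. The state ahead equals $\Ub_0$ near both end points. We extend it to the left, periodically in $y$ and equal to $\Ub_0$ for large $-x$. Altogether we obtain a piecewise smooth solution on some $[0,T_0]\times\R^2$, with period $2$ in $y$ and with Lax shocks as its only discontinuities. It equals a translate of $\Ub$ in a disc of some radius $d_0\in(0,1)$ around each point $(0,2j)$, $j\in\mathbb Z$.

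The functions $U^R(t/T,\vx/T)$ and $U^M(t/T,\vx/T)$ are solutions on $[0,T]\times\R^2$ with the same data. For small $T\le T_0$ they equal $\Ub$ for $|\vx|\ge d_0/2$. In each disc we may therefore insert a translate of either of them. All these choices have the same initial data, and different choices give different solutions. \qed

\section{Concluding Remarks}\label{s:conclude}

\begin{remark}
Both theorems hold in every dimension larger than two, by taking solutions independent of the additional variables. Restricting to $y>0$, Theorem \ref{t:main} gives two solutions for the reflection of a shock at a flat solid wall.
\end{remark}

\begin{remark}
Both solutions satisfy $\partial_t(\vr\Phi(s))+\Div(\vr\Phi(s)\vv)\ge0$ for every nondecreasing $\Phi\in C^1$, and entropy is produced only on shocks. All shocks are uniformly stable. Thus uniqueness cannot be restored by bounded variation, by strong traces, by additional entropies of this kind, or by any criterion which tests the discontinuities one at a time and accepts Lax shocks and slip lines.
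\end{remark}

\begin{remark}
For large $c_v$ the slip lines are linearly stable as well, in the sense of the classical condition $u_2-b>(c_2^{2/3}+c_3^{2/3})^{3/2}$. Indeed, at $\xi=0$ we have $u_2-b>u_0/2$ and $c_2^2<c_3^2=a\nu u_0^2$. So the condition holds for $c_v\ge17$ and small $\xi$.
\end{remark}

\begin{remark}
Our solutions are local in time, and our data are specially constructed perturbations of Riemann data. We do not know whether piecewise smooth solutions can be non-unique for smooth data, for the exact Riemann data of \cite{El}, or for the planar Riemann data of \cite{KKMM}. We also do not know whether vanishing viscosity distinguishes between $U^R$ and $U^M$. For a weak planar shock in a barotropic gas such a selection result was recently obtained in \cite{CCVW}.
\end{remark}

\end{document}
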